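\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\def\R{\mathbb R}\def\p{\partial}\def\na{\nabla}\def\vp{\varphi}\def\ep{\epsilon}
\def\les{\lesssim}\def\Op{\mathrm{Op}}\def\dv{\operatorname{div}}\def\curl{\operatorname{curl}}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cT{\mathcal T}
\def\bU{\mathbf U}\def\bQ{\mathbf Q}\def\bS{\mathbf S}\def\bG{\mathbf G}
\def\bF{\mathbf F}\def\bY{\mathbf Y}\def\bw{\mathbf w}\def\bq{\mathbf q}
\def\sm{\mathsf m}\def\su{\mathsf u}\def\fa{\mathfrak a}
\def\Uo{\mathring U}\def\uk{\underline k}\def\ok{\overline k}
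\newcommand{\jp}[1]{\langle #1\rangle}\def\jt{\jp t}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Global regularity and transverse asymptotic stability of one-dimensional solitary gravity water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the small-amplitude line solitary waves of the three-dimensional gravity water-waves system are nonlinearly asymptotically stable under small, smooth, localized perturbations. No a priori bound is assumed. The perturbed solution is global, and it converges in Sobolev norms on the whole plane to the sum of a bent solitary wave and a free linear wave. The same holds, whatever the amplitude, for every solitary wave that has the linear stability property established by Rousset and Sun for small waves. The main difficulty is that the oscillations of the crest decay only at the Burgers rate and emit a wake of critical size for the KP-II scaling. We control this wake in spaces of bounded quadratic variation with scale-invariant time weights. Regularity is then propagated by combining a normal form with a monotone weight that moves with the wave.
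\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of three-dimensional gravity water waves near a line solitary wave. The fluid is inviscid, incompressible and irrotational, and it occupies the domain $\{-1<z<\zeta(t,X)\}$, where $X=(x,y)\in\R^2$. Gravity and depth are normalized to one, and there is no surface tension. Let $\vp$ be the trace of the velocity potential on the surface and $G[\zeta]$ the Dirichlet--Neumann operator. Then $U=(\zeta,\vp)$ solves
\begin{equation}\label{ww}
\p_t\zeta=G[\zeta]\vp,\qquad
\p_t\vp=-\zeta-\frac12|\na\vp|^2+\frac{(G[\zeta]\vp+\na\zeta\cdot\na\vp)^2}{2(1+|\na\zeta|^2)},
\end{equation}
which we abbreviate as $\p_tU=\cF(U)$. We write $\cD U=(\zeta,\na\vp)$. The horizontal and vertical velocities on the surface are denoted by $V$ and $B$, and $\fa=1+(\p_t+V\cdot\na)B$ is the Taylor coefficient.

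Near the state of rest, global solutions of the three-dimensional problem were constructed by Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu} in infinite depth, and by Wang \cite{Wang} over a flat bottom. In infinite depth, the localization of the data was weakened by Zheng \cite{Zheng} and removed by Ifrim--Pineau--Tataru \cite{IPT}.

Much less is known near a solitary wave. With surface tension, the stability theorems of Mielke \cite{Mielke} and Buffoni \cite{Buffoni} are conditional: they apply as long as the solution exists and stays in a bounded set of a stronger space. For strong surface tension, line solitary waves are transversely unstable \cite{RT}. Without surface tension the energy-momentum functional is strongly indefinite. Linear asymptotic stability of small waves was nevertheless proved by Pego and Sun \cite{PS} for one-dimensional perturbations, and by Rousset and Sun \cite{RS} for two-dimensional ones.

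Nonlinear transverse stability is known for two semilinear models of \eqref{ww}, the KP-II equation (Mizumachi \cite{Miz}) and the Benney--Luke equation (Mizumachi--Shimabukuro \cite{MS}). In both, global existence is not an issue. The closest result to ours is the theorem of Rousset and Sun \cite{RS2} for the quasilinear ionic Euler--Poisson system in $\R^3$. That problem has two transverse variables, so that the modulations and the linear waves both decay faster than here. For \eqref{ww}, nonlinear stability is raised as an open problem in \cite{RS,RS2}. We solve this problem here. To our knowledge, this is the first result giving global smooth solutions for an open set of data around a solitary water wave.

\subsection{The line solitary waves}
A line solitary wave of speed $c>1$ is a solution $Q_c(x-ct)$ of \eqref{ww}, with $Q_c=(\zeta_c,\vp_c)$ normalized by $\vp_c(+\infty)=0$. We shall use the following properties.

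\smallskip\noindent
{\bf (W)} The wave $Q_c$ belongs to a family which is smooth in $c$. There is $d>0$ such that $|\p_x^n\p_c^j(\zeta_c,\vp_c')|\le C_{n,j}e^{-d|x|}$ for all $n,j$, locally uniformly in $c$. Moreover $\zeta_c\ge0$, $\sup V_1<c$ and $\inf\fa>0$ for this wave.

\smallskip
For $c=(1-\ep^2)^{-1/2}$ with $\ep$ small, Beale \cite{Beale} constructed waves with $\zeta_c\approx\ep^2\operatorname{sech}^2(\sqrt3\,\ep x/2)$. They satisfy (W) with $d=d_0\ep$ for a fixed $d_0>0$; see also \cite{PS,RS}. From now on $c$ is fixed, $Q=Q_c$ and $\bQ=\cD Q$.

\subsection{Linearization about line solitary waves}
Let $\cL=c\p_x+D\cF(Q)$, $\cL(\eta)=e^{-iy\eta}\cL e^{iy\eta}$ and $H^n_a=e^{-ax}H^n$. Let $\mathcal X_a$ be the space of pairs $f$ such that $(f_1,f_2-B_cf_1)\in L^2_a\times H_a^{1/2}$, where $B_c$ is the vertical velocity of $Q$. We use this space on both $\R$ and $\R^2$. We say that $Q$ is \emph{linearly stable with weight $a$} if the two properties below hold.

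\smallskip\noindent
{\bf (L1)} For $|\eta|\le\eta_0$, the operator $\cL(\eta)$ has a spectral projection $\Pi(\eta)=\sum_{k=1,2}g_k(\eta)\jp{g_k^*(\eta),\cdot}$. Here $g_k\in\mathcal X_a(\R)$ and $g_k^*\in\mathcal X_a(\R)^*$ are real, even and smooth in $\eta$, and
\[
\cL(\eta)g_1=(\Re\lambda)g_1-(\Im\lambda)^2g_2,\quad \cL(\eta)g_2=g_1+(\Re\lambda)g_2,\quad g_1(0)=-Q',\quad g_2(0)=\p_cQ .
\]
The function $\lambda(\eta)=\overline{\lambda(-\eta)}=i\lambda_1\eta-\lambda_2\eta^2+O(\eta^3)$ is smooth, $\lambda_1,\lambda_2>0$, and $\Re\lambda\le-\lambda_2\eta^2/2$. The operator $\cL(0)$ is invertible on $\ker\Pi(0)$.

\smallskip\noindent
{\bf (L2)} $\cL$ generates a semigroup on $\mathcal X_a(\R^2)$, and $e^{t\cL}\big(1-\mathbf 1_{|D_y|\le\eta_0}\Pi(D_y)\big)$ decays exponentially in operator norm.

\begin{thm}[Rousset--Sun \cite{RS}]\label{thm-RS}
Let $0<\hat a<\sqrt3/4$. If $\ep$ is small enough, Beale's wave is linearly stable with weight $a=\hat a\ep$.
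\end{thm}

This is Theorem 1.2, Corollary 1.5 and Lemma 2.1 of \cite{RS}, written in our units; for $\eta=0$ see also \cite{PS}. The basis is obtained by writing the suitably normalized resonant mode as $g_1+i(\Im\lambda)g_2$.

\subsection{Main results}

\begin{thm}\label{thm-main}
There exist an integer $N$ and $\hat a,\ep_0>0$ with the following property. Let $0<\ep\le\ep_0$, let $Q_c$ be Beale's wave, and let $a=\hat a\ep$. There are $\delta_0,C>0$ such that, if
\begin{equation}\label{data}
\delta:=\big\|\jp X^2(1+e^{2ax})(U_0-Q_c)\big\|_{H^{N+1}(\R^2)}\le\delta_0,
\end{equation}
then the solution of \eqref{ww} with data $U_0$ exists for all $t\ge0$, and $U-Q_c(x-ct)\in L^\infty_{loc}([0,\infty);H^N)$.

Moreover, there are functions $\gamma(t,y)$, $\sigma(t,y)$ and a solution $U_+$ of the linear system $\p_tU_+=D\cF(0)U_+$, with $\|\cD U_+(t)\|_{H^{10}}\le C\delta$, such that for all $t\ge0$:
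\begin{align}
\|\gamma\|_{L^\infty}+(1+t)^{1/2}\|(\p_t\gamma,\p_y\gamma,\sigma)\|_{L^\infty}&\le C\delta,\label{m1}\\
\|U(t,x+ct+\gamma,y)-Q_{c+\sigma}(x)\|_{H^{10}_a(\R^2)}&\le C\delta(1+t)^{-3/4},\label{m2}\\
\|\cD U(t)-\bQ(x-ct-\gamma)\|_{W^{10,\infty}(\R^2)}&\le C\delta(1+t)^{-1/100},\label{m3}\\
\|\cD U(t)-\bQ(x-ct-\gamma)-\cD U_+(t)\|_{H^{10}(\R^2)}&\le C\delta(1+t)^{-1/100}.\label{m4}
\end{align}
\end{thm}

The smallness of the wave enters only through Theorem \ref{thm-RS}. We in fact prove the following.

\begin{thm}\label{thm-gen}
Let $Q_c$ be a line solitary wave of any amplitude satisfying {\rm(W)}. There is $a_0>0$ such that, if $Q_c$ is linearly stable with a weight $a\in(0,a_0]$, then the conclusions of Theorem \ref{thm-main} hold for $Q_c$.
\end{thm}

\begin{rmk}
The integer $N$ is large and the exponent $1/100$ is not optimal. The linear hypothesis is not expected to hold for steep waves \cite{KT}. The proof uses dispersion in two horizontal directions, so it does not apply to perturbations that are periodic in $y$ or independent of $y$.
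\end{rmk}

\subsection{Outline of the proof and main difficulties}
We follow the general scheme of \cite{RS2}, which builds on \cite{Miz}. The solution is split as $\cD U=\bS+\bw$, where $\bS$ is a modulated solitary wave. Weighted estimates show that $\bw$ decays near the crest. The terms containing $\bS$ can then be viewed as a source in the equation of $\bw$ around the flat surface. Each of the three steps meets a borderline situation.

\subsubsection{The crest}
The pair $(\p_y\gamma,\sigma)$ solves a one-dimensional dissipative wave system, for which quadratic terms are critical. As in \cite{Miz,MS}, a conservation law is needed to put them in divergence form, and we use the local conservation of momentum. The decay of the source is then only $t^{-3/4}$ in $L^2$ and $t^{-1/2}$ in $L^1$.

\subsubsection{The wake}
This source is not integrable in time. It moves faster than all linear waves, however, and the wave that it emits at frequency $k\ll1$ is $O(\delta k^{1/2})$ in $L^2$. This is exactly the critical size for the KP-II scaling. We therefore use the spaces of bounded quadratic variation with which Hadac, Herr and Koch \cite{HHK} treated KP-II in $\dot H^{-1/2,0}$. Two further problems arise: our bound is not square summable in $k$ at the critical level, and \eqref{ww} loses derivatives. We solve both by propagating, at time $T$, a gain of a small power of $k^2T$ and $k^3T$ or of their inverses. These are the scales of the crest and of the dispersion. The interaction of the frequencies $k\approx T^{-1/2}$ with high frequencies carries no such gain, and there we use the speed of the source a second time. As a result, $\bw$ belongs to $L^2_tW^{r,\infty}$. For the role of this norm near the flat surface in infinite depth, see \cite{Zheng}.

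\subsubsection{The high-order energy}
The cubic terms involving $\bw$ are removed by a pseudodifferential normal form, in the spirit of \cite{AD}. The terms involving $\bS$ do not decay at all. They are absorbed by a bounded increasing weight in $x-ct$, a variant of Alinhac's ghost weight \cite{Al}. It is enough to obtain a bound $t^{\theta N}$ in $H^N$ with $\theta$ small, so that all sufficiently smoothing terms can be ignored.

\smallskip
\textbf{Organization of the paper.} Section \ref{s2} sets up the decomposition and the bootstrap. The three steps above are carried out in Sections \ref{s3}, \ref{s4} and \ref{s5}. The theorems are proved in Section \ref{s6}. The appendices contain the elliptic and linear dispersive estimates.

\section{Decomposition of the solution}\label{s2}

For the time variable we set $\jt=1+t$. Implicit constants never depend on $\delta$ or on time.

\subsection{Structure of the system}
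Given a small $\kappa>0$, define the \emph{envelope}
\[
[f]_n(X)=\big\|e^{-\kappa\jp{x'-x}-\kappa\jp{y'-y}}f(X')\big\|_{H^n_{X'}} .
\]
It is comparable to a constant on unit balls. For $p\ge2$ we have $\|[f]_n\|_{L^p}\les\|f\|_{W^{n,p}}$. For $p=2$ the two sides are equivalent, also with a weight $e^{a'x}$, $|a'|\le\kappa/2$. By interpolation,
\begin{equation}\label{conv}
\textstyle\prod_{i=1}^j[f]_{l+n_i}\les[f]_l^{\,j-1}[f]_{l+n_1+\dots+n_j}.
\end{equation}

We extend the system to pairs $\bU=(\zeta,\bq)$ in which $\bq$ need not be a gradient. In the fluid domain let $\su=(\bq,0)+\na_{X,z}\Psi$, where $\Delta\Psi=-\dv\bq$, $\Psi|_{z=\zeta}=0$ and $\p_z\Psi|_{z=-1}=0$. If $\bq=\na\vp$, then $\su$ is the fluid velocity. Set
\begin{gather*}
(V,B)=\su|_{z=\zeta},\qquad \cJ=\int_{-1}^\zeta(\su_1,\su_2)\,dz,\qquad \cH=\zeta+\tfrac12|\bq|^2-\tfrac12(1+|\na\zeta|^2)B^2,\\
\cT_1=\tfrac12\zeta^2-\zeta\cH+\int_{-1}^\zeta\big(\tfrac12|\su|^2-\su_1^2\big)dz,\qquad \cT_2=-\int_{-1}^\zeta\su_1\su_2\,dz .
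\end{gather*}
Then $\cF(U)=-(\dv\cJ,\cH)(\cD U)$, and $\bU=\cD U$ solves
\[
\p_t\bU=\dv\bG(\bU)=\p_x\bG_1(\bU)+\p_y\bG_2(\bU):=-(\dv\cJ,\na\cH).
\]
Let $\Lambda=\sqrt{|D|\tanh|D|}$ and $B^1=\Lambda^2\Delta^{-1}\dv\bq$. Denoting by $\bG^{(3)}$ the cubic Taylor remainder of $\bG$ at $0$, we have
\begin{equation}\label{quad}
\dv\bG(\bU)=\begin{pmatrix}B^1\\-\na\zeta\end{pmatrix}
-\begin{pmatrix}\dv(\zeta\bq)+\Lambda^2(\zeta B^1)\\ \frac12\na(|\bq|^2-(B^1)^2)\end{pmatrix}+\dv\bG^{(3)}(\bU).
\end{equation}
The momentum density $\cP(U)=\zeta\p_x\vp$ satisfies, for every $U$,
\begin{equation}\label{mom}
D\cP(U)\cF(U)=\p_x\cT_1+\p_y\cT_2 .
\end{equation}
Both identities are checked in Appendix \ref{appA}. Finally, let $\cM f=(f_1,f_2-Bf_1)$. Along a solution, the shape derivative formula \cite[Chapters 3--4]{Lannes} gives
\begin{equation}\label{lin}
\cM\big(\p_t-D\cF(U)\big)\cM^{-1}=\p_t-L^\sharp,\qquad
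L^\sharp=\begin{pmatrix}-\dv(V\cdot)&G[\zeta]\\-\fa&-V\cdot\na\end{pmatrix}.
\end{equation}

A superscript $\gamma$ indicates that a map has been conjugated by the shear $x\mapsto x+\gamma(y)$. This amounts to replacing $\p_y$ by $\p_y-\gamma_y\p_x$, so only $\gamma_y$ is involved. The next lemma, proved in Appendix \ref{appA}, says that our maps are local up to exponential tails. We set $m=6$.

\begin{lem}\label{lem-loc}
Let $\cG$ be one of $V,B,\bG,\dv\bG,\cF,\cT_1,\cT_2$, or a sheared version, seen as a function of $\mathsf U=(\bU,\gamma_y)$ or $(\cD U,\gamma_y)$. Let $\mathsf U$ lie in a bounded set of $W^{m,\infty}$, with $\zeta\ge-1/2$. If $\kappa$ is small in terms of this set and of $N$, then pointwise
\[
|D^j\cG(\mathsf U)(h_1,\dots,h_j)|\les[h_1]_m\cdots[h_j]_m,\qquad 1\le j\le N+5 .
\]
\end{lem}

These maps commute with translations, so space derivatives are computed by the chain rule. Suppose that $\mathsf U$ has bounded derivatives and that $h$ is small in $W^{m,\infty}$. With \eqref{conv} we get, for $j\ge1$, $j+l+|\beta|\le N+5$ and $0\le\vartheta\le1$,
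\begin{equation}\label{tame}
\big|\p^\beta D^{j+l}\cG(\mathsf U+\vartheta h)(h^{\otimes j},f_1,\dots,f_l)\big|\les[h]_m^{j-1}[h]_{m+|\beta|}\textstyle\prod_i[f_i]_{m+|\beta|}.
\end{equation}
All our Taylor remainders are estimated in this way. If the derivatives of $f$ up to order $n$ are bounded by a product of envelopes, then $[f]_n$ is bounded by the convolution of this product with $e^{-\kappa|x|-\kappa|y|}$. Hence it obeys the same bounds in the mixed Lebesgue norms used below.

\subsection{Choice of the parameters}
Let $\alpha=1/100$. When it appears in an exponent, $C$ denotes an absolute constant. We fix $\theta$ with $1/\theta\in\mathbb N$ so small that $C\theta\le\alpha/100$ for each such constant. We then take, in this order,
\[
\rho=m+1+2/\theta,\qquad r\gg\rho,\qquad s=r+20+10m,\qquad N\ge100s\ \text{ even}.
\]
The size of $r$ is dictated by Section \ref{s5} and depends only on $\rho$. Note that $\theta N\ge100$. Next we fix $\kappa$ by Lemma \ref{lem-loc}, decrease $d$ so that $d\le\kappa/2$, and assume
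\begin{equation}\label{a0}
a\le d/100,\qquad c\cos(2a)\ge1 .
\end{equation}
This defines $a_0$.

\subsection{Modulation and bootstrap assumptions}
Given $\gamma(t,y)$, let
\[
\tilde U(t,x,y)=U(t,x+ct+\gamma,y),\qquad h=\tilde U-Q,\qquad h_\gamma=h-\gamma Q'.
\]
The unknown $h_\gamma$ is familiar from the stability theory of viscous waves, see for instance \cite{JNRZ}. We have
\begin{equation}\label{eqh}
\p_th=(c+\gamma_t)\p_x\tilde U+\cF^\gamma(\tilde U).
\end{equation}
The right-hand side vanishes at $(h,\gamma_y,\gamma_t)=0$. Let $\cN$ be what remains of it after its linear part in these variables is subtracted. Differentiating $\cF^{\vartheta\gamma}(Q(\cdot+\vartheta\gamma))=-cQ'(\cdot+\vartheta\gamma)$ at $\vartheta=0$ shows that this linear part is $\gamma_tQ'+\cL h_\gamma$. Therefore
\begin{equation}\label{eqhg}
(\p_t-\cL)h_\gamma=\cN .
\end{equation}

Let $\chi$ be an even cutoff, equal to one near $0$ and supported in a small part of $(-\eta_0,\eta_0)$ where $\Im\lambda(\eta)/\eta>0$. We define $\gamma$, and then $\sigma,v,b$, by
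\begin{equation}\label{mod}
\gamma=\chi(D_y)\jp{g_1^*(D_y),h_\gamma},\quad \sigma=\chi(D_y)\jp{g_2^*(D_y),h_\gamma},\quad v=h-\sigma\p_cQ,\quad b=(\gamma_y,\gamma_t,\sigma).
\end{equation}
The first equation is implicit, but the derivative of $h_\gamma$ with respect to $\gamma$ is $\p_xh$. At $t=0$, the contraction principle thus gives a solution of size $O(\delta)$ in $L^1\cap L^\infty$. The implicit function theorem continues it in $L^2\cap L^\infty$ as long as $h$ is small in $L^\infty_yH^2_a$. The Fourier support of $b$ is bounded, so that $\|[b]_n\|_{L^p_y}\les\|b\|_{L^p}$ for all $n$ and $p$, and likewise for $b_y$.

In the original coordinates, with $(\zeta^\sigma,\vp^\sigma)=Q+\sigma\p_cQ$, we set
\[
\Uo=U-Q(x-ct),\qquad \bS=(\zeta^\sigma,\p_x\vp^\sigma,-\gamma_y\p_x\vp^\sigma)(x-ct-\gamma),\qquad \bw=\cD U-\bS .
\]
Thus $\bS$ is exponentially localized near $x=ct$. In the sheared coordinates,
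\begin{equation}\label{wv}
\bw=\big(v_1,\ \p_xv_2,\ (\p_y-\gamma_y\p_x)v_2+\sigma_y\p_c\vp_c\big).
\end{equation}

Let $\delta_1=\delta^{1/2}$. In Sections \ref{s3}--\ref{s5} we assume that, on an interval $[0,t^*]$,
\begin{align}
\|\gamma\|_{L^\infty}+\jt^{1/4}\|b\|_{L^2}+\jt^{3/4}\big(\|b_y\|_{L^2}+\|v\|_{H^s_a}\big)&\le\delta_1,\label{B1}\\
\|\bw\|_{H^r}+\jt^\alpha\|\bw\|_{W^{r,\infty}}&\le\delta_1,\label{B2}\\
\jt^{-\theta N}\|\Uo\|_{H^{N-2}}&\le\delta_1 .\label{B3}
\end{align}
We shall show that the three left-hand sides are $O(\delta)$.

\section{Estimates near the solitary wave}\label{s3}

In this section $p\in\{1,2\}$ and $\|f\|_{p,n}=\|e^{ax}[f]_n\|_{L^p_yL^2_x}$. The norm $\|\cdot\|_{2,n}$ is equivalent to that of $H^n_a$. The norm $\|\cdot\|_{1,n}$ is equivalent to the sum of the $H^n_a$ norms over the strips $|y-j|\le1$, $j\in\mathbb Z$.

\begin{prop}\label{p-near}
We have $\|\gamma\|_{L^\infty}\les\delta$ and
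\[
\jt^{-1/2}\|b\|_{L^p}+\|(b_y,\sigma_t,\gamma_t-\sigma)\|_{L^p}+\|v\|_{p,s}\les\delta\jt^{-1+\frac1{2p}} .
\]
\end{prop}

We prove three lemmas first.

\begin{lem}\label{l-semi}
Let $E(t)=e^{t\cL}(1-\chi(D_y)\Pi(D_y))$ and $\tilde\chi\in C_c^\infty(-\eta_0,\eta_0)$. For some $\beta_0>0$,
\[
\|E(t)f\|_{p,s}\les e^{-\beta_0t}\|f\|_{p,s+2m},\qquad
\|\p_y^j\tilde\chi(D_y)e^{t\lambda(\pm D_y)}\|_{L^1\to L^p}\les\jt^{-\frac{j+1}2+\frac1{2p}} .
\]
Moreover, the $g_k$ are smooth in $\eta$ with values in every $H^n_a(\R)$.
\end{lem}

\begin{proof}
By \eqref{lin}, $\cL$ is conjugate to an operator $L$ which equals $(c-V_1)\p_x$ plus a term of order $1/2$ in the scale $H^n_a\times H_a^{n+1/2}$. The norm of index $n+1$ in this scale is therefore equivalent to the sum of the norms of index $n$ of $f$, $Lf$ and $\p_yf$. This gives the regularity of $g_k$ and extends (L2) to every index. Since $\Re\lambda<0$ away from $\eta=0$, the case $p=2$ follows. It also follows that $e^{t\cL}$ grows at most linearly.

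Now let $f$ be supported in $|y|\le1$. By Lemma \ref{lem-loc}, $[y,\cL]$ maps $H_a^{n+m+1}$ to $H^n_a$. The identity
\[
yE(t)f=e^{t\cL}yE(0)f+\int_0^te^{(t-t')\cL}[y,\cL]E(t')f\,dt'
\]
then gives $\|yE(t)f\|_{2,s}\les\jt\|f\|_{2,s+2m}$. We use $\|g\|^2_{1,s}\les\|g\|_{2,s}\|\jp yg\|_{2,s}$ and sum over unit strips to obtain the case $p=1$.

By Plancherel's theorem, the kernel $\Gamma$ of the last operator satisfies $\|\Gamma\|_{L^2}\les\jt^{-1/4-j/2}$ and $\|(y\pm\lambda_1t)\Gamma\|_{L^2}\les\jt^{1/4-j/2}$. Hence $\|\Gamma\|_{L^1}\les\jt^{-j/2}$.
\end{proof}

The second lemma compensates for all the losses of derivatives.

\begin{lem}\label{l-loss}
We have $\|v\|_{H_a^{s+5m}}\les\delta_1\jt^{-3/4+\alpha/2}$.
\end{lem}

\begin{proof}
We work in the frame moving with speed $c$, and set $\cL_0=c\p_x+D\cF(0)$. By \eqref{tame},
\begin{equation}\label{flat}
(\p_t-\cL_0)\Uo=f,\qquad |f|+|\na f|\les\big(e^{-d|x|}+[\Uo]_{2m}\big)[\Uo]_{2m}.
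\end{equation}
By \cite[Appendix B]{RS} and \eqref{a0}, $|\Im\Lambda(\xi_1+2ia,\xi_2)|\le2a/\cos(2a)\le2ac$. The explicit symbol of $e^{t\cL_0}$ then shows that its norm from $H^1_{2a}$ to $L^2_{2a}$ is $O(\jt)$.

By \eqref{B1}, $\|\gamma\|_{L^2}+\|\Uo\|_{H^{2m}_a}\les\delta_1\jt$. Hence $\|f\|_{H^1_{2a}}\les\delta_1\jt^2$ and $\|\Uo\|_{L^2_{2a}}\les\delta_1\jt^4$. With \eqref{conv} and \eqref{B3}, we find
\[
\|v\|_{H_a^{N/2-1}}\les\|\Uo\|_{L^2_{2a}}^{1/2}\|\Uo\|_{H^{N-2}}^{1/2}+\delta_1\jt\les\delta_1\jt^{\theta N}.
\]
Interpolating with the bound in $H^s_a$ costs a factor $\jt^{C\theta}$.
\end{proof}

Write $\cN=\cN_0+\cN_1$, where $\cN_0$ is the value of $\cN$ for $v=0$ and the same $b$. Recall that $\cF^\gamma(0)=0$ for all $\gamma$. For $|\beta|\le s+2m$ and $n=s+5m$, Lemma \ref{lem-loc} and \eqref{tame} give
\begin{gather*}
|\p^\beta\cN_0|\les\min(1,e^{-dx})[b]_n^2,\qquad|\p^\beta\p_y\cN_0|\les\min(1,e^{-dx})[b]_n[b_y]_n,\\
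|\p^\beta\cN_1|\les([b]_n+[\cD v]_m)[v]_n .
\end{gather*}
By \eqref{wv} and \eqref{B2}, the envelope $[\cD v]_m$ is $O(\delta_1\jt^{-\alpha})$ in $L^\infty$ and $O(\delta_1)$ in $L^2_yL^\infty_x$. Also $\|b\|_{L^\infty}\les\delta_1\jt^{-1/2}$. Since $\delta_1^2=\delta$, we obtain
\begin{equation}\label{Nest}
\|\cN_0\|_{p,s+2m}+\jt^{\alpha/2}\|\cN_1\|_{p,s+2m}\les\delta\jt^{-1+\frac1{2p}},\qquad\|\p_y\cN_0\|_{1,s}\les\delta\jt^{-1}.
\end{equation}

We call $f(t,y)$ a \emph{flux} if $f=f'+f''$ with
\[
\|f'\|_{L^1}+\jt^{1/2}\|\p_yf'\|_{L^1}\les\delta\jt^{-1/2},\qquad\|f''\|_{L^p}\les\delta\jt^{-1+\frac1{2p}-\frac\alpha2}.
\]
A flux is $O(\delta\jt^{-1+1/(2p)})$ in $L^p$. By \eqref{Nest}, $\jp{g(D_y),\cN}$ is a flux for every $g\in C_c^\infty(\R;\mathcal X_a^*)$. In particular, $n_k=\chi(D_y)\jp{g_k^*(D_y),\cN}$ is a flux. We need more for $n_2$.

\begin{lem}\label{l-cons}
We have $n_2=\chi(D_y)(\p_tf_1+f_3)+\p_yf_2$, where $f_1,f_2$ are fluxes, $\hat f_2$ is supported in $\operatorname{supp}\chi$, and $\|f_3\|_{L^1}\les\delta\jt^{-5/4}$.
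\end{lem}

\begin{proof}
Linearizing \eqref{mom} shows that the nonzero functional $f\mapsto\int D\cP(Q)f\,dx$ vanishes on the range of $\cL(0)$. By (L1), this range is the kernel of $g_2^*(0)$, so the two functionals are proportional. Since $g_2^*(\eta)-g_2^*(0)$ is divisible by $\eta$, it suffices to treat $\int D\cP(Q)\cN\,dx$.

In the sheared coordinates, \eqref{mom} reads
\[
D\cP(\tilde U)\big[(c+\gamma_t)\p_x\tilde U+\cF^\gamma(\tilde U)\big]=\p_x\cK+\p_y\cT_2^\gamma,\qquad\cK=(c+\gamma_t)\cP+\cT_1^\gamma-\gamma_y\cT_2^\gamma .
\]
This holds for arbitrary $(h,\gamma_y,\gamma_t)$, so we may subtract the constant and linear parts. Since $\cP$ is quadratic, \eqref{eqh} yields
\begin{equation}\label{momnl}
D\cP(Q)\cN=-\p_t\cP(h)+\p_x\cK^{nl}+\p_y\cT_2^{nl},
\end{equation}
where $nl$ denotes the second-order Taylor remainder. Put
\[
\Theta_0=e^{-d|x|}[b]_{2m},\qquad\Theta_1=\min(1,e^{-dx})[b_y]_{2m}+[v]_{2m},
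\]
so that $\|\Theta_1\|_{L^2_a}\les\delta_1\jt^{-3/4}$. The maps $\cK$ and $\cT_2^\gamma$ vanish to second order at $\cD\tilde U=0$, whatever $\gamma$. Hence
\[
|\cP(h)|+|\cK^{nl}|+|\cT_2^{nl}|\les\Theta_0^2+\Theta_1^2,\qquad|\p_y\cP(h)|+|\p_y\cT_2^{nl}|\les(\Theta_0+\Theta_1)\Theta_1 .
\]

Let $\ell=\frac2d\log\jt$, so that $e^{2a\ell}\le\jt^{1/25}$. We integrate \eqref{momnl} in $x$ against $H(x+\ell)$, where $H$ is smooth, vanishes on $(-\infty,-1]$ and equals one on $[0,\infty)$. The above bounds show that $\int H\cP(h)\,dx$ and $\int H\cT_2^{nl}dx$ are fluxes. The terms containing $H'$ are bounded in $L^1_y$ by $\delta e^{-2d\ell}+\delta e^{2a\ell}\jt^{-3/2}$. Finally, $\int(1-H)D\cP(Q)\cN\,dx$ is bounded in $L^1_y$ by $e^{-(d-a)\ell}\|\cN\|_{1,1}$. These last terms form $f_3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-near}]
By \eqref{eqhg}, \eqref{mod} and (L1),
\begin{equation}\label{modeq}
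\gamma_t=\Re\lambda(D_y)\gamma+\sigma+n_1,\qquad\sigma_t=-(\Im\lambda(D_y))^2\gamma+\Re\lambda(D_y)\sigma+n_2 .
\end{equation}
Set $z_\pm=\sigma\pm i\Im\lambda(D_y)\gamma-\chi(D_y)f_1$. Since $\lambda(0)=0$, Lemma \ref{l-cons} gives
\[
(\p_t-\lambda(\pm D_y))z_\pm=\p_y(f'+f'')+\chi(D_y)f_3,
\]
where $f'+f''$ is a flux. Let $j\in\{0,1\}$ and $\iota=\frac{j+1}2-\frac1{2p}\in[0,\frac34]$. We estimate $\|\p_y^jz_\pm\|_{L^p}$ by Duhamel's formula and Lemma \ref{l-semi}.
\begin{itemize}
\item The data and the interval $[0,t/2]$ contribute $\delta\jt^{-\iota}\big(1+\jt^{-1/2}\int_0^t\jp{t'}^{-1/2}dt'\big)$.
\item On $[t/2,t]$, the terms $\p_yf'$ and $f_3$ contribute $\delta\jt^{-1}\int_0^t\jp{t'}^{-\iota}dt'$.
\item On $[t/2,t]$, the term $\p_yf''$ contributes $\delta\jt^{-1+\frac1{2p}-\frac\alpha2}\int_0^t\jp{t'}^{-\frac{j+1}2}dt'$.
\end{itemize}
All three are $O(\delta\jt^{-\iota})$. This proves the bounds on $\sigma$, $\gamma_y$ and their $y$-derivatives. The bounds on $\gamma_t-\sigma$ and $\sigma_t$ follow from \eqref{modeq}, and $\|\gamma\|_{L^\infty}\le\|\gamma_y\|_{L^1}$. Finally,
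\[
v=E(t)h_\gamma(0)+\int_0^tE(t-t')\cN\,dt'+\big(g_1(D_y)-g_1(0)\big)\gamma+\big(g_2(D_y)-g_2(0)\big)\sigma .
\]
Since $g_k(\eta)-g_k(0)$ is divisible by $\eta^2$, Lemma \ref{l-semi} and \eqref{Nest} give the bound on $v$.
\end{proof}

We can now describe the source seen by $\bw=(w_0,\bq)$. We have
\begin{equation}\label{eqw}
\p_t\bw=\dv\bG(\bw)+\bF,\qquad\bF=-\p_t\bS+\dv\bY,\qquad\bY=\bG(\bS+\bw)-\bG(\bw).
\end{equation}

\begin{prop}\label{p-source}
The function $F=(\bF,\curl\bq)$ satisfies
\begin{equation}\label{F1}
\big\|\jp{x-ct}^4[F]_{r+20}\big\|_{L^p_yL^2_x}\les\delta\jt^{-1+\frac1{2p}},
\end{equation}
and it can be written as
\begin{equation}\label{F2}
F=\p_tF_0+\p_xF_1+\p_yF_2,\qquad\|\jp{x-ct}F_j\|_{L^1_yL^2_x}\les\delta .
\end{equation}
\end{prop}

\begin{proof}
For the curl, both statements follow from
\begin{equation}\label{curl}
\curl\bq=-\curl\big(\sigma\,\p_c\vp_c'(x-ct-\gamma)\,(1,-\gamma_y)\big)=\sigma_y\,\p_c\vp_c'(x-ct-\gamma).
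\end{equation}
By \eqref{tame}, the term $\dv(\bY-\bG(\bS))$ and its derivatives up to order $r+20$ are $O(e^{-d|x-ct|}[\bw]_{s-1})$. By \eqref{wv} and Proposition \ref{p-near}, it satisfies \eqref{F1}.

Consider next $-\p_t\bS+\dv\bG(\bS)$. In the sheared coordinates, it equals
\[
(c+\sigma)\p_x\bS+(\dv\bG)^\gamma(\bS)
\]
up to localized multiples of $\sigma_t$, $\gamma_{ty}$ and $\gamma_t-\sigma$. If $\sigma$ and $\gamma_y$ are constants, this expression is $O(|b|^2e^{-d|x|})$. Indeed, it vanishes for the oblique wave $Q_{c+\sigma}(x/\sqrt{1+\gamma_y^2})$ once the speed is replaced by $(c+\sigma)\sqrt{1+\gamma_y^2}$. In general, we freeze $\sigma$ and $\gamma_y$ at the point $y$ under consideration. By Lemma \ref{lem-loc}, the expression and its derivatives change by $O(e^{-d|x|}[b-b(y)]_s(y))$. The last envelope has $L^p_y$ norm $O(\|b_y\|_{L^p})$. This proves \eqref{F1}.

For \eqref{F2}, let $\bS^0$ and $\bY^0$ be $\bQ$ and $\bG(\bQ)$ evaluated at $x-ct-\gamma$. Since $c\bQ+\bG_1(\bQ)=0$,
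\[
\bF=-\p_t(\bS-\bS^0)+\dv(\bY-\bY^0)+\p_x(\gamma_t\bS^0-\gamma_y\bY^0_2).
\]
Each function differentiated here is $O\big(e^{-d|x-ct|}([b]_m+[\bw]_m)\big)$.
\end{proof}

\section{Dispersive estimates for the wake}\label{s4}

As in \cite{RS2}, we use the Helmholtz decomposition of the velocity. Here we keep its divergence-free part as a second unknown:
\[
u=\big(w_0+i\Lambda\Delta^{-1}\dv\bq,\ |D|^{-1}\curl\bq\big).
\]
Below, $\sm$ denotes various multipliers with $|\p^\beta\sm(\xi)|\les|\xi|^{-|\beta|}\jp\xi$, and $u^+=u$, $u^-=\bar u$. Then $\bw$ is a sum of terms $\sm(D)u^\pm$. By \eqref{quad} and \eqref{eqw},
\begin{equation}\label{equ}
(\p_t+i\Lambda)u=\cR_2+\cR_3+\sm(D)F .
\end{equation}
Here $\cR_2$ is a finite sum of terms $|D|\sm_0(D)\big(\sm_1(D)u^\pm\cdot\sm_2(D)u^\pm\big)$, and $\cR_3=|D|\sm(D)\bG^{(3)}(\bw)$. In the second component, the right-hand side is just $|D|^{-1}\curl\bF+i\Lambda|D|^{-1}\curl\bq$. We extend $u$ outside $[0,t^*]$ as a free wave.

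\subsection{Functional framework}
Let $P_k$, $k\in2^{\mathbb Z}$, be the Littlewood--Paley projections. Set $u_k=P_ku$, $\uk=\min(k,1)$ and $\ok=\max(k,1)$. The operator $P_k\sm(D)$ is a convolution with a kernel of $L^1$ norm $O(\ok)$, so it is harmless in all the norms below. For a right-continuous function $f:I\to L^2$, let
\[
|f|_{\mathcal V(I)}^2=\sup_{t_0<\dots<t_n}\sum_j\|e^{it_{j+1}\Lambda}f(t_{j+1})-e^{it_j\Lambda}f(t_j)\|_{L^2}^2,\qquad\|f\|_{\mathcal V}=|f|_{\mathcal V}+\|f\|_{L^\infty L^2}.
\]
For $f$ at frequency $k$, and for $2<q\le4$ with $\frac1q+\frac1{\tilde q}=\frac12$, let
\[
\|f\|_{G_q(I)}=|f|_{\mathcal V(I)}+\ok^{-1}\|f\|_{L^q(I;L^{\tilde q})}.
\]
Define $q_0$ by $\frac12-\frac1{q_0}=\frac\alpha2$. For $T\ge1$ let $I_T=\{T\le\jt\le2T\}$, and set
\[
\omega_k=\uk^{1/2}\,\ok^{-r-10},\qquad\varrho(k,T)=\mathsf g(\uk^2T)+\mathsf g(\uk^3T),\qquad\mathsf g(\tau)=\min(\tau,\tau^{-1})^\alpha .
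\]
The weight $\varrho$ is uniformly summable over dyadic $T$, and also over $k\les1$. Our norm is
\[
\|u\|_Z=\sup_k\frac1{\omega_k}\Big(\|u_k\|_{L^\infty L^2}+\sup_{1\le T\le4\jp{t^*}}\ \max_{q\in\{q_0,4\}}\frac{\|u_k\|_{G_q(I_T)}}{\varrho(k,T)}\Big).
\]

\begin{prop}\label{p-far}
We have $\|u\|_Z\les\delta$. Consequently, with $\|u\|_*=\sum_k\ok^{r+2}\|u_k\|_{L^\infty}$,
\begin{equation}\label{far}
\|\bw\|_{H^r}+\jt^\alpha\big(\|\bw\|_{W^{r,\infty}}+\|u\|_*\big)\les\delta,\qquad\int_0^{t^*}\|u\|_*^2\,dt\les\delta^2 .
\end{equation}
\end{prop}

Let us first deduce \eqref{far}. We have $\sum_k\uk^{1/2}\ok^{-1}\varrho(k,T)\les T^{-\alpha}$. For $t\in I_T$, we compare $u_k(t)$ with $e^{-i(t-t')\Lambda}u_k(t')$, where $t'\in I_T$ and $|t-t'|\le1$. By Bernstein's inequality, this gives $\|u_k(t)\|_{L^\infty}\les\ok^4\|u_k\|_{G_4(I_T)}$. Moreover $\|u_k\|_{L^2(I_T;L^\infty)}\les T^{\alpha/2}\ok^2\|u_k\|_{G_{q_0}(I_T)}$. These bounds imply \eqref{far}.

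The rest of the section proves the bound on $\|u\|_Z$. We use the following estimates, established in Appendix \ref{appB}. Given $\mu>0$, we write $f^{lo}=e^{-it\Lambda}\chi_0(D_t/\mu)e^{it\Lambda}f$ and $f^{hi}=f-f^{lo}$, where $\chi_0\in C_c^\infty(-1,1)$ equals one near $0$.

\begin{lem}\label{l-disp}
Let $f$ and $g$ be at frequencies $k$ and $K$. Let $|I|\les T$, $2<q\le4$ and $k'>0$. Then
\begin{gather}
\|e^{-it\Lambda}P_k\|_{L^1\to L^\infty}\les\ok^{3/2}|t|^{-1},\qquad\|f\|_{L^q(I;L^{\tilde q})}\les\ok\min(1,\uk^3T)^{1/8}\|f\|_{\mathcal V}\quad(T\ge1),\label{str}\\
\Big\|\int_0^te^{-i(t-t')\Lambda}F\,dt'\Big\|_{\mathcal V}\les\|\jp{x-ct}F\|_{L^2L^2},\qquad\|\jp{k'(x-ct)}^{-1}f\|_{L^4L^2}\les k'^{-1/4}\|f\|_{\mathcal V},\label{smooth}\\
\mu^{1/2}\|f^{hi}\|_{L^2L^2}+\|f^{hi}\|_{\mathcal V}\les\|f\|_{\mathcal V},\label{modul}\\
\|fg\|_{L^2L^2}\les k^{1/4}K\|f\|_{\mathcal V}\|g\|_{\mathcal V}\qquad(k\le1,\ K\ge2^7).\label{bil}
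\end{gather}
If $\xi_1+\xi_2+\xi_3=0$, and the smallest and the largest of these frequencies have sizes $k_-$ and $k_+$, then for all signs
\begin{equation}\label{phase}
|\Lambda(\xi_1)\pm\Lambda(\xi_2)\pm\Lambda(\xi_3)|\gtrsim\uk_-\uk_+^2 .
\end{equation}
\end{lem}

\subsection{The linear wake}

\begin{lem}\label{l-wake}
Let $u^{lin}$ solve $(\p_t+i\Lambda)u^{lin}=\mathbf 1_{[0,t^*]}\sm(D)F$ with $u^{lin}(0)=u(0)$. Then $\|u^{lin}\|_Z\les\delta$.
\end{lem}

\begin{proof}
For dyadic $S\ge1$, let $u^S$ be the contribution of the times in $I_S$. The initial value $\bw(0)$ is $O(\delta)$ in $W^{r+20,1}\cap H^{r+20}$, and we include its evolution in $u^1$. We claim that
\begin{equation}\label{incr}
\|u^S_k\|_{\mathcal V}\les\delta\omega_k\min\big(\uk^2S,(\uk^2S)^{-1}\big)^{1/4}.
\end{equation}
If $\uk^2S\ge1$, this follows from \eqref{smooth} and \eqref{F1} with $p=2$.

If $k^2S<1$, we use \eqref{F2} and put $g=e^{it\Lambda}P_kF_0$. Then
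\[
e^{it\Lambda}P_kF=\p_tg+e^{it\Lambda}P_k(\p_xF_1+\p_yF_2-i\Lambda F_0).
\]
By \eqref{smooth} and Bernstein's inequality in $y$, the last term contributes $\delta k^{3/2}S^{1/2}$. By Bernstein's inequality, $\|g\|_{L^2}\les\delta k$. The identity itself and \eqref{F1} with $p=1$ give $\|\p_tg\|_{L^2}\les\delta kS^{-1/2}$. The square of the quadratic variation of $g$ on $I_S$ is at most $2\|g\|_{L^\infty L^2}\|\p_tg\|_{L^1L^2}\les\delta^2k^2S^{1/2}$. This proves \eqref{incr}.

Estimate \eqref{incr} controls $\|u^{lin}_k\|_{\mathcal V}$ and $|u_k^{lin}|_{\mathcal V(I_T)}$ as required. By \eqref{str}, it also controls the Strichartz norms when $\tau=\uk^3T\le16$.

Let $\tau>16$. By \eqref{incr}, the terms with $\uk^2S\ge\tau^{1/2}$ contribute $\delta\omega_k\tau^{-1/8}$. For the other terms $S\le T/4$. The dispersive estimate and \eqref{F1} with $p=1$ then give
\[
\|u_k^S\|_{L^2(I_T;L^\infty)}\les\delta\,\ok^{-r-10}(S/T)^{1/2}=\delta\omega_k(\uk^2S/\tau)^{1/2}.
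\]
We interpolate with the $L^\infty L^2$ bound and sum over $S$. This gives $\delta\omega_k\tau^{-1/(2q)}\le\delta\omega_k\tau^{-1/8}$ in $L^qL^{\tilde q}$.
\end{proof}

\subsection{Reduction to an estimate on a dyadic time interval}
On bounded time intervals, $P_k$ applied to the right-hand side of \eqref{equ} is $O(\uk\,\ok^{-r-12})$ in $L^2$. Hence $\|u\|_Z$ is finite and continuous in $t^*$. It is $O(\delta)$ for $t^*=0$. We may therefore assume that $\|u\|_Z\le\delta_1$.

Choose $\psi_S(t)=\psi(\jt/S)$, with $\psi\in C_c^\infty(1/2,2)$, such that $\sum_S\psi_S^3=1$ on $[0,\infty)$. Let $\tilde I_S=\{t\ge0:S/2\le\jt\le2S\}$. A \emph{test function} is a function $\phi$ at frequency $K$, supported in $[0,t^*]$, with $\|\phi\|_{\mathcal V}\les1$. We put $A=\|\phi\|_{G_4(\tilde I_S)}\les1$.

\begin{prop}\label{p-key}
For every test function and every dyadic $S\ge1$,
\begin{equation}\label{key}
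\omega_K^{-1}\Big|\int\psi_S^3\,\jp{\cR_2+\cR_3,\phi}\,dt\Big|\les\delta\varrho(K,S)A^{1/8}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{p-far}, assuming Proposition \ref{p-key}]
We estimate $u^{nl}_K=P_K(u-u^{lin})$ by duality. All the test functions below are truncated to $[0,t^*)$.

For the $L^2$ norm at a given time, $\phi$ is a truncated free wave, and we sum \eqref{key} over $S$. For $|u_K^{nl}|_{\mathcal V(I_T)}$, we take $\phi=\sum_j\mathbf 1_{[t_j,t_{j+1})}e^{-it\Lambda}\phi_j$ with $t_j\in I_T$ and $\sum\|\phi_j\|_{L^2}^2\le1$. Then only $S\approx T$ contributes.

By \eqref{str}, it remains to bound the Strichartz norms on $I_T$ of the free wave that equals $u_K^{nl}$ at the left endpoint of $I_T$. The test function is
\[
\phi=\mathbf 1_{\jt<T}\int_{I_T}e^{-i(t-t')\Lambda}P_Kg(t')\,dt',\qquad\|g\|_{L^{q'}L^{\tilde q'}}\le\overline K^{-1}.
\]
Let $S\le T/16$. Then $\phi$ is a free wave on $\tilde I_S$. The dispersive estimate gives $\|\phi(t)\|_{L^{\tilde q}}\les\overline K\,T^{-1/q}$ there, and hence $\|\phi(t)\|_{L^4}\les\overline K\,T^{-1/4}$. Thus $A\les(S/T)^{1/4}$ for all $S\les T$. Since $\varrho(K,S)\les(T/S)^\alpha\varrho(K,T)$ and $\alpha<1/32$, the sum over $S$ is $O(\delta\varrho(K,T))$.
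\end{proof}

\subsection{Proof of Proposition \ref{p-key}}
By \eqref{B3}, on $\tilde I_S$,
\begin{equation}\label{veryhigh}
\|u_k\|_{L^2}\les\delta_1k^{4-N}S^{\theta N}\les\delta_1k^{4-N/2}\les\delta_1k^{-N/5}S^{-10}\qquad\text{for }k\gtrsim S^{2\theta}.
\end{equation}

\subsubsection{Cubic terms}
On $\tilde I_S$ we have $\|\bw\|_{L^4W^{m,4}}\les\delta_1S^{-\alpha}$. By \eqref{veryhigh}, we also have $\|\bw\|_{L^4W^{r+13+m,4}}\les\delta_1S^{-\alpha+C\theta}$. Then \eqref{tame} gives $\|\bG^{(3)}(\bw)\|_{L^{4/3}W^{r+13,4/3}}\les\delta S^{-2\alpha}$. The contribution of $\cR_3$ to \eqref{key} is thus $O(\delta\underline K^{1/2}S^{-2\alpha}A)$, which is acceptable.

\subsubsection{A trilinear estimate}
Let $\delta J$ be the contribution to the left-hand side of \eqref{key} of a term of $\cR_2$ with inputs at frequencies $k_1\ge k_2$. Let $k_-$ and $k_+$ be the minimum and the maximum of $k_1,k_2,K$. With a small constant $c_0$, set
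\[
\mu=c_0\,\uk_-\uk_+^2,\qquad\nu=\mu S,\qquad\tau=\uk_+^3S,\qquad\varrho_i=\varrho(k_i,S).
\]
We have to estimate $\int\prod_{i=1}^3(\psi_Sf_i)^\pm\,dXdt$, where $f_1,f_2,f_3$ are $u_{k_1},u_{k_2},\phi$ up to multipliers. The problem is critical in the sense that no power of a low frequency survives in
\[
\underline K\,\omega_K^{-1}\omega_{k_1}\omega_{k_2}\,\mu^{-1/2}\,\ok_+^{\,C}\approx\Xi:=\ok_+^{\,C}\big(\overline K/\ok_1\ok_2\big)^{r+10}.
\]

First apply H\"older's inequality with two factors in $L^4L^4$ and one in $L^\infty L^2$. This costs $S^{1/2}=\mu^{-1/2}\nu^{1/2}$. We may place either $\phi$ or the factor of lowest frequency in $L^4L^4$. By \eqref{str} and $\uk_-^3S\approx\nu^3\tau^{-2}$, we get
\begin{equation}\label{J1}
J\les\Xi\min\big(\nu^{1/2}A,\ \nu^{7/8}\tau^{-1/4}\big).
\end{equation}

Now let $\nu\ge1$, so that $S$ is large. On $\tilde I_S$, write $f_i$ as a free wave plus a function of $\mathcal V$ norm $O(|f_i|_{\mathcal V(\tilde I_S)})$. The high-modulation part of $\psi_S$ times a free wave is $(1-\chi_0(D_t/\mu))\psi_S$ times that wave. With \eqref{modul}, this gives
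\[
\mu^{1/2}\|(\psi_Sf_i)^{hi}\|_{L^2L^2}+\|(\psi_Sf_i)^{hi}\|_{\mathcal V}\les|f_i|_{\mathcal V(\tilde I_S)}+\nu^{-1/2}\|f_i\|_{L^\infty L^2}.
\]
By \eqref{phase}, the product of the three low-modulation parts has integral zero. In each of the other terms, we put a high-modulation factor in $L^2L^2$ and the two remaining factors in $L^4L^4$. Hence
\begin{equation}\label{J2}
J\les\Xi(\varrho_1+\nu^{-1/2})(\varrho_2+\nu^{-1/2})(A+\nu^{-1/2})\les\Xi\big(\varrho_1\varrho_2A+\nu^{-1/2}\big).
\end{equation}
We take the geometric mean of $\nu^{-1/2}$ and the two quantities in \eqref{J1}, with weights $\frac34,\frac18,\frac18$. For $\nu<1$ we use \eqref{J1} alone. In all cases,
\begin{equation}\label{J3}
J\les\Xi(J'+J''),\qquad J'=\mathbf 1_{\nu\ge1}\varrho_1\varrho_2A,\qquad J''=\min(\nu,\nu^{-1})^{1/5}(1+\tau)^{-1/32}A^{1/8}.
\end{equation}

\subsubsection{Bounded output frequencies}
Let $K\le2^{10}$, so that $\Xi\les\ok_+^{-1}$. Set $\tau_K=\underline K^3S$.

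If $k_+\approx K$, then $\tau\approx\tau_K$ and the sum is essentially over $k_2\les K$. We get
\[
\sum J'\les\varrho(K,S)A,\qquad\sum J''\les\min(\tau_K^{1/5},\tau_K^{-1/32})A^{1/8}.
\]

If $k_+\gg K$, then $k_1\approx k_2\approx k_+$, $\tau\ge\tau_K$ and $\nu\approx\tau_K^{1/3}\tau^{2/3}$. The condition $\nu\ge1$ forces $\tau\gtrsim\max(\tau_K,\tau_K^{-1/2})\ge1$, and then $\varrho_1\varrho_2\les\tau^{-2\alpha}$. For $J''$, we use $\min(\nu,1)^{1/5}\le\nu^{1/32}\les\tau_K^{1/96}\tau^{1/48}$ when $\tau_K\le1$. We obtain
\[
\sum\Xi J'\les\min(\tau_K^\alpha,\tau_K^{-2\alpha})A,\qquad\sum\Xi J''\les\min(\tau_K^{1/96},\tau_K^{-1/32})A^{1/8}.
\]
Since $\alpha\le1/96$, this proves \eqref{key} for $K\le2^{10}$.

\subsubsection{High output frequencies}
Let $K>2^{10}$. Then $k_1\approx k_+$ and $\varrho_1\approx\varrho(K,S)\approx S^{-\alpha}$. The terms with $k_+\ge S^{2\theta}$ contribute $O(\delta S^{-1}A)$, by \eqref{veryhigh} and H\"older's inequality. For the others, $\Xi\les S^{C\theta}$, so it suffices to gain a factor $S^{-\alpha/10}$ beyond $S^{-\alpha}$.

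The term $J''$ has this gain and is summable in $k_2$. The term $J'$ involves $O(\log S)$ values of $k_2$. It has the gain as well, through $\varrho_2$, unless
\begin{equation}\label{range}
S^{-3/4}\le k:=k_2\le S^{-3/10}.
\end{equation}
We claim that $J\les k_+^CS^{-2\alpha}$ in this range. This finishes the proof, because $\min(S^{-2\alpha},J')\les S^{-3\alpha/2}A^{1/2}$.

In the range \eqref{range} we have $\mu\approx k$. Consider first the part $(\psi_Su_k)^{lo}$. One of the two other factors must then have high modulation. We apply \eqref{modul} to that factor and \eqref{bil} to the remaining product. Since $\|\psi_Su_k\|_{\mathcal V}\les\delta_1k^{1/2}$, the contribution to $J$ is at most $k_+^Ck^{1/4}\le k_+^CS^{-3/40}$.

For the other part we use the equation. There is a bounded, rapidly decreasing function $\Gamma$ such that
\[
(\psi_Su_k)^{hi}(t)=\int\Gamma(\mu t')e^{-it'\Lambda}\big[\psi_S'u_k+\psi_S\mathbf 1_{[0,t^*]}P_k(\cR_2+\cR_3+\sm(D)F)\big](t-t')\,dt'.
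\]
The terms without $F$ are bounded in $L^2L^2$ by
\[
k^{-1}\big(\delta_1k^{1/2}S^{-1/2}+k\|\bw\|^2_{L^4(\tilde I_S;W^{m,4})}\big)\les\delta_1S^{-2\alpha},
\]
and we put $f_1$ and $f_3$ in $L^4L^4$.

Let $u^F$ be the term with $F$. The kernel of $e^{-it'\Lambda}P_k\sm(D)$ is $O\big(k^2(1+k|t'|)^4\jp{kX}^{-4}\big)$. By \eqref{F1} with $p=2$ and the Cauchy--Schwarz inequality in $y$,
\[
|u^F|\les\delta k^{1/2}S^{-3/4}\jp{k(x-ct)}^{-2}.
\]
The second estimate in \eqref{smooth} then gives
\[
\int\psi_S^2|u^Ff_1f_3|\,dXdt\les\delta k^{1/2}S^{-3/4}\cdot S^{1/2}\cdot k^{-1/2}\|\psi_Sf_1\|_{\mathcal V}\|\psi_Sf_3\|_{\mathcal V}.
\]
This contributes at most $k_+^CS^{-1/4}$ to $J$. The claim and Proposition \ref{p-key} are proved. \qed

\section{The high-order energy estimate}\label{s5}

\begin{prop}\label{p-energy}
Let $\mathcal Z=\cM\Delta^{N/2}\Uo$. Then $\|\Uo\|_{H^N}+\|\mathcal Z\|_{L^2\times H^{1/2}}\les\delta\jt^{\theta N}$.
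\end{prop}

By Propositions \ref{p-near} and \ref{p-far}, $\|\p_t\Uo\|_{L^2}\les\|\cD\Uo\|_{H^m}\les\delta\jt$. Hence
\begin{equation}\label{low}
\|\Uo\|_{L^2}\les\delta\jt^2 .
\end{equation}
Let $N'=N-2/\theta$. We denote by $R$ any term with $\|R\|_{L^2}\les\|\Uo\|_{H^{N'}}$.

All symbols below are cut off near $\xi=0$, and symbolic expansions are stopped at order $-\rho-2$. Their remainders then produce terms $R$. This requires a number of derivatives of the coefficients that depends only on $\rho$. We take $r$ larger than this number, and recall that $\cD U$ is bounded in $W^{r,\infty}$.

We use the classical expansion of the Dirichlet--Neumann operator, obtained by factorizing the Laplacian near the surface \cite{SU,AM}:
\[
G[\zeta]=\Op(\lambda^{(1)}+\lambda^{(0)}+\cdots),\qquad\lambda^{(1)}=\sqrt{(1+|\na\zeta|^2)|\xi|^2-(\na\zeta\cdot\xi)^2}.
\]
Here $\lambda^{(j)}$ is homogeneous of degree $j$. It is a smooth function of $\xi$, of $\na\zeta$ and of finitely many derivatives of $\na\zeta$, and for $j\le0$ it vanishes for a flat surface. The remainder includes the effect of the bottom. It is bounded from $H^{-\rho}$ to $H^1$, also with polynomial weights, uniformly for $\zeta\ge-1/2$ bounded in $W^{r,\infty}$. We do not need it to be small.

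\subsection{Reduction to a scalar equation}
Let $\cA=D\cF(U)$ and $Y=\Delta^{N/2}\Uo$. We apply $\Delta^{N/2}$ to $\p_t\Uo=\cF(U)-\cF(Q)$ and use the Fa\`a di Bruno formula, splitting each argument $\p^\beta U$ into $\p^\beta Q+\p^\beta\Uo$.

Consider the terms in which one factor $\Uo$ carries at least $N-\rho$ derivatives. The other derivatives fall on the coefficients of $\cA$. These terms therefore add up, modulo low frequencies, to
\[
\cA Y+\sum_{1\le|\beta|\le\rho}(\operatorname{ad}_\p^\beta\cA)\,\mathsf p_\beta(D)Y,
\]
where $\operatorname{ad}_{\p_j}=[\p_j,\cdot]$ and $\mathsf p_\beta$ is scalar and homogeneous of degree $-|\beta|$.

The other terms, including the differences $(D^j\cF(U)-D^j\cF(Q))(\p^{\beta_1}Q,\dots)$, are estimated by Lemma \ref{lem-loc}. Together with their gradients, they are bounded by products $\prod_i[\cD\Uo]_{m+n_i}$ with $n_i\le N-\rho$ and $\sum n_i\le N+1$. Factors with $m+n_i\le r$ are bounded, and we apply \eqref{conv} with $l=r$ to the remaining ones. This gives the bound $[\cD\Uo]_{N-\rho+m}$. These terms are thus $O(\|\Uo\|_{H^{N'}})$ in $H^1$.

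By \eqref{lin}, up to such errors,
\[
\p_t\mathcal Z=L^\sharp\mathcal Z+\mathcal B\mathcal Z,\qquad\mathcal B=\sum_\beta\cM(\operatorname{ad}^\beta_\p\cA)\mathsf p_\beta(D)\cM^{-1}.
\]
The operator $\mathcal B$ has order zero. Let $\mathsf L=\big(\begin{smallmatrix}-iV\cdot\xi&\lambda^{(1)}\\0&-iV\cdot\xi\end{smallmatrix}\big)$. The principal symbol of $\cA$ is $\cM^{-1}\mathsf L\cM$, so that of $\mathcal B$ is $\sum_j\mathsf p_{e_j}(\p_j\mathsf L+[\mathsf L,\p_j\cM])$. Its lower left entry vanishes. Hence $\mathcal B$ has order zero on $L^2\times H^{1/2}$ as well.

We now set
\[
W=\sqrt\fa\,\mathcal Z_1+i\,\Op\big(\sqrt{\lambda^{(1)}}\big)\mathcal Z_2,\qquad\mathsf T=V\cdot\na+\tfrac12\dv V,
\]
and let $\Omega$ be the symmetric part of $\Op(\sqrt{\fa\lambda^{(1)}})$. By ellipticity and interpolation,
\begin{equation}\label{coer}
\|\Uo\|_{H^N}+\|\mathcal Z\|_{L^2\times H^{1/2}}\les\|W\|_{L^2}+\|\Uo\|_{L^2}.
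\end{equation}
The symbolic calculus gives
\begin{equation}\label{eqW}
(\p_t+\mathsf T+i\Omega)W=\Op(s_1)W+\Op(s_2)\overline W+R .
\end{equation}
The $s_i$ are finite sums of homogeneous symbols of degree at most $0$. They are smooth functions of $\xi$ and of the list $\mathsf J$ formed by
\[
\na\zeta,\quad\na V,\quad B,\quad\fa-1,\quad(\p_t+V\cdot\na)\na\zeta,\quad(\p_t+V\cdot\na)\fa
\]
and finitely many of their space derivatives. They vanish for $\mathsf J=0$, since the computation is exact for constant coefficients.

\subsection{Normal form}
Let $\vartheta=\jp{x-ct}^{-1}$. We use three classes of symbols.
\begin{itemize}
\item A symbol is \emph{negligible} if $|\p_X^\beta\p_\xi^{\beta'}n|\les(\vartheta^2+\|u\|_*^2)\jp\xi^{-|\beta'|}$ for the derivatives that we need.
\item It is \emph{linear} if it is a finite sum of terms $(\sm(D)u^\pm)(t,X)\,\mathsf p(\xi)$ with $\mathsf p$ homogeneous of degree at most $0$. Here $\sm$ may grow at infinity at a polynomial rate depending on $\rho$.
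\item A linear symbol is \emph{null} if each $\sm$ is $\Lambda$ times such a multiplier.
\end{itemize}
Using the equation to eliminate time derivatives, we view $\mathsf J$ as a function of $\cD U=\bS+\bw$. By Lemma \ref{lem-loc},
\[
\mathsf J=D\mathsf J(0)\bw+O(e^{-d|x-ct|}+\|u\|_*^2).
\]
Each component of $D\mathsf J(0)$ is a multiplier with a smooth symbol that vanishes at $\xi=0$. For instance, the linear parts of $B$ and $\fa-1$ are $B^1$ and $-\Lambda^2w_0$. It follows that $s_i$ is the sum of a null linear symbol $s_i^{lin}$ and a negligible symbol.

Let $\p_t^0$ act on linear symbols by $u^\pm\mapsto\mp i\Lambda u^\pm$. It maps the linear symbols onto the null ones. We look for linear symbols $b_1$ and $b_2$, of orders $0$ and $-1/2$, such that modulo terms of order $-\rho-2$
\begin{align*}
\p_t^0b_1+i\sum_{|\beta|\ge1}\tfrac1{\beta!}\p_\xi^\beta|\xi|^{1/2}D_X^\beta b_1&=-s_1^{lin},\\
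2i|\xi|^{1/2}b_2+\p_t^0b_2+i\sum_{|\beta|\ge1}\tfrac1{\beta!}\p_\xi^\beta|\xi|^{1/2}D_X^\beta b_2&=-s_2^{lin}.
\end{align*}
In each equation we invert the first term and iterate, gaining half an order at every step. This is possible in the first equation because $s_1^{lin}$ is null, and because $D_X^\beta$ of a linear symbol is null for $|\beta|\ge1$.

Set $\tilde W=W+\Op(b_1)W+\Op(b_2)\overline W$. We claim that
\begin{equation}\label{eqWt}
(\p_t+\mathsf T+i\Omega)\tilde W=\Op(n_1)W+\Op(n_2)\overline W+R,
\end{equation}
where $n_1$ and $n_2$ are negligible. Indeed, by the choice of $b_i$, the linear symbols cancel. Put $\Omega'=\Omega-|D|^{1/2}$. Apart from the negligible parts of $s_i$, two kinds of terms remain.

The first kind consists of $[\mathsf T,\Op(b_i)]$, $[\Omega',\Op(b_1)]$, $\Omega'\Op(b_2)+\Op(b_2)\Omega'$, and the compositions of $\Op(b_i)$ with the right-hand side of \eqref{eqW} or its conjugate. These have order at most zero. Their symbols are $O\big(\|u\|_*(\|u\|_*+\vartheta^2)\big)$.

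The second kind is $(\p_t-\p_t^0)b_i$. By \eqref{equ}, its coefficients are of the form $\sm(D)(\cR_2+\cR_3)$ or $\sm(D)F$. The former are $O(\|u\|_*^2)$, the factor $|D|$ in $\cR_2+\cR_3$ making the low frequencies summable. The latter are $O(\vartheta^2)$ by \eqref{F1} with $p=1$, since the kernel of $\sm(D)\jp D^{-l}$ is $O(\jp X^{-2})$ for $l$ large in terms of $\rho$. This proves \eqref{eqWt}.

\subsection{Proof of Proposition \ref{p-energy}}
Let $\varpi=\exp(M\arctan(x-ct))$, where $M$ is a large constant. By (W), $c-V_1\ge c_1>0$. Since $\mathsf T+i\Omega$ is skew-symmetric,
\begin{multline*}
\frac12\frac d{dt}\|\varpi\tilde W\|_{L^2}^2+Mc_1\|\vartheta\varpi\tilde W\|_{L^2}^2\\
\le\big|\jp{[\Omega,\varpi]\tilde W,\varpi\tilde W}\big|+\big|\jp{\varpi(\Op(n_1)W+\Op(n_2)\overline W+R),\varpi\tilde W}\big|.
\end{multline*}
This is justified at the regularity $W\in L^\infty L^2$ by Friedrichs' lemma.

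A negligible symbol can be written as $\vartheta^2n'+\|u\|_*^2n''$, with $n'$ and $n''$ bounded symbols of order zero. Commutators with $\varpi$ gain one derivative and, up to terms $R$, a factor $\vartheta^2$. If $\delta$ is small in terms of $M$, the norms of $W$ and $\tilde W$ with the weights $\varpi$ or $\vartheta\varpi$ agree within a factor $2$. Hence the right-hand side is at most
\[
C_1\|\vartheta\varpi\tilde W\|^2_{L^2}+C_M\Big(\|\vartheta W\|_{H^{-1/2}}^2+\|u\|_*^2\|W\|_{L^2}^2+\|\Uo\|_{H^{N'}}\|W\|_{L^2}\Big),
\]
where $C_1$ does not depend on $M$. We fix $M$ with $Mc_1\ge C_1+1$. For every $\iota>0$, interpolation and Young's inequality give
\begin{gather*}
\|\vartheta W\|_{H^{-1/2}}\le\iota\|\vartheta W\|_{L^2}+C_\iota\|\Uo\|_{H^{N'}},\\
\|\Uo\|_{H^{N'}}\le\iota\jt^{-1}\|\Uo\|_{H^N}+C_\iota\jt^{\theta N/2-1}\|\Uo\|_{L^2}.
\end{gather*}
We apply these two inequalities in turn, each with a small enough $\iota$, and use \eqref{low} and \eqref{coer}. Then $\mathcal E=\|\varpi\tilde W\|^2_{L^2}$ satisfies
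\[
\mathcal E'\le\big(C_2\|u\|_*^2+\jt^{-1}\big)\mathcal E+C_2\delta^2\jt^{\theta N+3}.
\]
By \eqref{far} and Gr\"onwall's inequality, $\mathcal E\les\delta^2\jt^{\theta N+4}\le\delta^2\jt^{2\theta N}$. We conclude by \eqref{coer}. \qed

\section{Proof of the main theorems}\label{s6}

For Beale's waves, $\kappa$ can be chosen independently of $\ep$, and $d=d_0\ep$. Thus \eqref{a0} holds for $\hat a=\min(d_0,1)/100$ and $\ep$ small. By Theorem \ref{thm-RS}, it suffices to prove Theorem \ref{thm-gen}.

\subsection{Local theory}
We use the Cauchy theory of Alazard, Burq and Zuily in uniformly local spaces \cite[Theorem 2.3]{ABZ}. Suppose that initially $\zeta,\vp\in H^N_{ul}$ and $V,B\in H_{ul}^{N-1/2}$, and that $1+\zeta$ and $\fa$ have positive lower bounds. Then there is a unique solution with the same properties, on a time interval that depends only on these bounds. This applies to \eqref{data}.

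For $\zeta,\vp\in H^N_{ul}$, the condition $V,B\in H^{N-1/2}_{ul}$ is equivalent to $\mathcal Z_2\in H^{1/2}_{ul}$. One implication follows from $\na\vp=V+B\na\zeta$. For the other, the variation of $(V,B)$ in a direction $\dot U$ is an operator of order one applied to $\dot\vp-B\dot\zeta$, plus a multiple of $\dot\zeta$.

We check that the norms used above are finite on compact subintervals of the lifespan. The derivation of \eqref{eqW} and \eqref{coer} remains valid with the weights $\jp{X/l}^{-2}$, uniformly in $l\ge1$. The weighted $L^2$ estimate for $(W,\Uo)$, Gr\"onwall's inequality and the limit $l\to\infty$ show that $W\in L^\infty L^2$ and $\Uo\in L^\infty H^N$.

Next, for bounded times, $e^{t\cL_0}$ is bounded on $L^2\times H^{1/2}$ with either of the weights $1$ and $e^{2ax}$. It is therefore bounded with the weights $(l^{-1}+e^{-2ax})^{-1}$, uniformly in $l$. We apply this to \eqref{flat}, using $[\Uo]_{2m}^2\les[\Uo]_0[\Uo]_{4m}$. Gr\"onwall's inequality gives $\Uo\in L^\infty L^2_{2a}$.

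By interpolation and the equation, $\Uo\in C(H^{N-2})\cap C^1(H_a^{s+10m})$. Hence $\gamma$ is $C^1$ in time, and the left-hand sides of \eqref{B1}--\eqref{B3} are continuous.

\subsection{Conclusion}
At $t=0$, these left-hand sides are $O(\delta)$. For $\gamma_t(0)$ this follows from \eqref{modeq}, since $\gamma_t$ enters $n_1$ only through $\gamma_t\p_xh$. As long as they are at most $\delta^{1/2}$, Propositions \ref{p-near}, \ref{p-far} and \ref{p-energy} show that they are $O(\delta)$. For $\delta$ small, the three propositions therefore hold during the whole lifespan.

The depth and $\fa$ stay close to those of the shifted solitary wave. Proposition \ref{p-energy} bounds the norms of the local theory on bounded time intervals. The solution is therefore global.

Estimates \eqref{m1} and \eqref{m2} follow from Proposition \ref{p-near}, since $Q_{c+\sigma}-Q-\sigma\p_cQ$ is $O(\delta^2\jt^{-3/4})$ in $H^{10}_a$. The difference $\bS-\bQ(x-ct-\gamma)$ is $O(\delta\jt^{-1/4})$ in $H^r$, so \eqref{m3} follows from \eqref{far}.

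Finally, we sum the bounds on $|u_k|_{\mathcal V(I_T)}$ over dyadic $T\gtrsim\jt$ and over $k$. This shows that $e^{it\Lambda}u(t)$ converges in $H^r$ at the rate $\delta\jt^{-\alpha}$. By \eqref{curl}, the second component of $u$ is $O(\delta\jt^{-1/4})$ in $H^r$. Let $u_+$ be the limit of the first component. We define $U_+=(\zeta_+,\vp_+)$ by $\zeta_++i\Lambda\vp_+=e^{-it\Lambda}u_+$, and \eqref{m4} follows. \qed

\appendix

\section{Study of the elliptic problem}\label{appA}

\begin{proof}[Proof of Lemma \ref{lem-loc}]
We flatten the domain by $z\mapsto z+(1+z)\zeta$, with $-1<z<0$. Then $\Psi$ vanishes at $z=0$ and solves
\[
\int P\na\Psi\cdot\na\Psi'=\int f\cdot\na\Psi'
\]
for all test functions $\Psi'$ vanishing at $z=0$. The matrix $P$ is uniformly positive definite, and $P,f$ are smooth functions of $z$, $\mathsf U$ and $\na\zeta$.

Let $\mathsf e$ be the weight that defines the envelope at the point $X$. We take $\Psi'=\mathsf e^{2j}\Psi$ and use Poincar\'e's inequality in $z$. If $j\kappa$ is small, this gives $\|\mathsf e^j\na\Psi\|_{L^2}\les\|\mathsf e^jf\|_{L^2}$. Elliptic regularity on unit boxes gives the same estimate in $H^4$. In particular, $\na\Psi$ is bounded in $H^4_{ul}$.

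The derivative $D^j\Psi(h_1,\dots,h_j)$ solves the same problem, with $f$ replaced by $D^jf$ minus a sum of terms $D^lP\,\na D^{j-l}\Psi$, $l\ge1$. Since $H^4$ is an algebra, induction on $j$ yields $\|\mathsf e^j\na D^j\Psi\|_{H^4}\les\prod_i[h_i]_m$. The lemma follows from Sobolev's embedding near $X$.
\end{proof}

For $\bq=\na\vp$, formula \eqref{quad} follows from the usual expansion $G[\zeta]=\Lambda^2-\dv(\zeta\na\cdot)-\Lambda^2\zeta\Lambda^2+\cdots$, see \cite{Lannes}. For divergence-free $\bq$ we have $\Psi=0$, so that $B=0$ and $\cJ=(1+\zeta)\bq$. Since $B$ and $\cJ$ are linear in $\bq$, the general case follows.

To prove \eqref{mom}, integrate the identity $\dv_{X,z}(\su_1\su-\frac12|\su|^2e_1)=0$ in $z$. With $(\zeta_t,\vp_t)=\cF(U)$, this gives
\[
V_1\zeta_t+\tfrac12(|V|^2+B^2)\zeta_x=\p_x\int_{-1}^\zeta\big(\tfrac12|\su|^2-\su_1^2\big)dz+\p_y\cT_2 .
\]
We have $\vp_x=V_1+B\zeta_x$ and $\vp_t=-\zeta-\frac12(|V|^2+B^2)+B\zeta_t$. The left-hand side is therefore $\zeta_t\vp_x-\zeta_x\vp_t-\zeta\zeta_x$, which gives \eqref{mom}.

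\section{Estimates for the flow linearized about the flat surface}\label{appB}

We recall from \cite[Section 2]{HHK} the properties of the atomic spaces $\mathcal U^q$. Their atoms are the functions $\sum_j\mathbf 1_{[t_j,t_{j+1})}e^{-it\Lambda}\phi_j$ with $\sum\|\phi_j\|_{L^2}^q=1$.
\begin{enumerate}
\item For $q>2$, the functions of $\mathcal V$ that vanish at $-\infty$ belong to $\mathcal U^q$, with a continuous embedding.
\item Linear and bilinear estimates of free waves in $L^q_t$ extend to $\mathcal U^q$.
\item An operator with norm at most $C'$ on $\mathcal U^2$ and at most $C''\ge C'$ on $\mathcal U^4$ has norm $O\big(C'(1+\log(C''/C'))\big)$ on $\mathcal V$.
\item Estimate \eqref{modul} holds.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{l-disp}]
As a function of $l=|\xi|$, the symbol satisfies $0<\Lambda'\le1$, $\Lambda'\approx\jp l^{-1/2}$ and $-\Lambda''\approx l\jp l^{-5/2}$. Let $l_2\ge l_3$ be the lengths of the two smallest frequencies. By monotonicity and concavity, the left-hand side of \eqref{phase} is at least
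\[
\Lambda(l_2)+\Lambda(l_3)-\Lambda(l_2+l_3)=\int_0^{l_2}\!\!\int_0^{l_3}|\Lambda''(l+l')|\,dl\,dl'\gtrsim\min(l_3,1)\min(l_2,1)^2 .
\]

We write the kernel of $e^{-it\Lambda}P_k$ in polar coordinates. If $|X|\ll|t|\Lambda'(k)$, the phase is not stationary. Otherwise we use the asymptotics of the Bessel function $J_0$ and van der Corput's lemma. The kernel is thus bounded by
\[
k^2\big(k\Lambda'(k)|t|\big)^{-1/2}\big(1+k^2|\Lambda''(k)t|\big)^{-1/2}\les\ok^{3/2}|t|^{-1}\min(1,k^3|t|)^{1/2}.
\]
The $TT^*$ argument and properties (1) and (2) give \eqref{str}.

We have $\p_{\xi_1}(c\xi_1-\Lambda(\xi))\ge c-1>0$. By Plancherel's theorem in $(t,y)$,
\[
\sup_{x'}\|(e^{-it\Lambda}f_0)(x'+ct,y)\|_{L^2_{t,y}}\les\|f_0\|_{L^2}.
\]
Hence $\|\jp{k'(x-ct)}^{-1}e^{-it\Lambda}f_0\|_{L^2L^2}\les k'^{-1/2}\|f_0\|_{L^2}$. The dual inequality with $k'=1$, applied on disjoint time intervals, is the first estimate in \eqref{smooth}. Interpolation with $L^\infty L^2$, followed by (1) and (2), gives the second.

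Finally, let $k\le1$ and $K\ge2^7$. For $|\xi'|\approx k$ and $|\xi-\xi'|\approx K$, the radial derivative in $\xi'$ of $\Lambda(\xi')+\Lambda(\xi-\xi')$ is bounded below by a positive constant. In polar coordinates, the level sets of this function therefore have coarea measure $O(k)$. By Plancherel's theorem and the Cauchy--Schwarz inequality, free waves satisfy \eqref{bil} with constant $k^{1/2}$, and so do pairs in $\mathcal U^2\times\mathcal U^2$. By the $L^4$ Strichartz estimate, \eqref{bil} holds on $\mathcal U^4\times\mathcal U^4$ with constant $K$. Applying (3) to each factor in turn gives the constant $k^{1/2}\log^2(K/k)\les k^{1/4}K$ on $\mathcal V\times\mathcal V$.
\end{proof}

\end{document}
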